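\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bfk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[H\"older regularity of horospheres]{H\"older regularity of horospheres in manifolds of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed Riemannian manifold of nonpositive curvature. We prove that the horospheres of its universal cover are uniformly $C^{2+\alpha}$ for every $\alpha<1$. If $M$ is a surface, we prove that the unstable distribution and the geometric potential of the geodesic flow are H\"older continuous with the sharp exponent $1/2$. In every dimension $n\ge3$ we show that both can fail to be H\"older, and we find their optimal modulus of continuity. This answers two questions recorded by Burns, Climenhaga, Fisher and Thompson.

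Gerber and Wilkinson obtained H\"older continuity on surfaces under hypotheses on the geodesics along which the curvature vanishes. We need no such hypotheses. We start from an estimate of Wyman, according to which a circle of radius $T$ has the curvature of the tangent horocycle up to an error $1/T$. We then bound the derivatives of the curvature of spheres in terms of $T$ and optimize the radius.
\end{abstract}

\maketitle

\section{Statement of results}

Let $M$ be a closed smooth Riemannian manifold of dimension $n\ge2$ with nonpositive sectional curvature, and let $X$ be its universal cover. The horospheres of $X$ are limits of spheres whose centers tend to infinity. Their second fundamental forms determine the stable and unstable distributions of the geodesic flow. We study the regularity of these forms.

In negative curvature horospheres are smooth, and the two distributions are H\"older continuous \cite{An}. On surfaces they are $C^1$ (see \cite{HK}). If the curvature may vanish, horospheres are still $C^2$ and the distributions are continuous \cite{Eb,HI,Es}. Ballmann, Brin and Burns \cite{BBB} showed that a horocycle need not be $C^3$. Gerber and Wilkinson \cite{GW} proved that horocycles are always $C^{2+1/2}$. They also proved that the distributions are H\"older on analytic surfaces, and on smooth surfaces satisfying conditions on the geodesics of zero curvature. Gerber and Ni\c tic\u a \cite{GN} computed H\"older exponents at such geodesics. In higher dimensions, Chen, Kao and Park \cite{CKP} obtained H\"older bounds near certain flat tori of codimension one.

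These distributions are basic objects in the ergodic theory of the flow, where there has been much recent progress (see \cite{RRW} for ergodicity on surfaces). Burns, Climenhaga, Fisher and Thompson \cite[\S1]{BCFT} record two open questions about them.
\begin{enumerate}
\item Are the horospheres of a rank one manifold $C^{2+\alpha}$ when $n>2$?
\item Are the unstable distribution and the geometric potential H\"older continuous? They note that this is open even for $n=2$.
\end{enumerate}
We show that the answer to the first question is yes. The answer to the second is yes for $n=2$, and no for every $n\ge3$.

\medskip
\noindent\textbf{Notation.} From now on $X$ is a complete, simply connected, smooth Riemannian $n$-manifold satisfying one of the following hypotheses.
\begin{itemize}
\item[(H1)] The sectional curvature is nonpositive, and $R$, $\nabla R$, $\nabla^2R$ are bounded.
\item[(H2)] There are no focal points, and $R$, $\nabla R$ are bounded.
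\end{itemize}
Having no focal points means that every nonzero Jacobi field vanishing at $t=0$ has increasing length for $t>0$. Thus (H1) implies (H2). The bounds are automatic when $X$ covers a closed manifold. Constants $C$ in upper bounds depend only on $n$ and these bounds.

We write $\pi:SX\to X$ for the unit tangent bundle, $g^t$ for the geodesic flow, and $\gamma_v$ for the geodesic with $\gamma_v'(0)=v$. Our sign convention makes the Jacobi equation $Y''+R(Y,\gamma')\gamma'=0$, and $R_v=R(\cdot,v)v$. Tensors at different points are compared by parallel transport $P$ along the connecting geodesic. We put
\[
\rho(v,w)=d(\pi v,\pi w)+\angle(Pv,w),
\]
which at small scales is comparable to the Sasaki distance. A vector $v$ is \emph{singular} if $\gamma_v$ carries a nonzero parallel Jacobi field orthogonal to $\gamma_v'$. The manifold has \emph{rank one} if some vector is not singular.

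\begin{definition}
For $v\in SX$, let $U(v)$ be the limit, as $T\to\infty$, of the Hessian at $\pi v$ of the distance from $\gamma_v(-T)$. We regard it as a symmetric endomorphism of $T_{\pi v}X$. If $n=2$ we write $\bfk(v)=\tr U(v)$.
\end{definition}

So $U(v)v=0$, and on $v^\perp$ the operator $U(v)$ is the second fundamental form of the horosphere with outer normal $v$. The function $\bfk$ is the critical curvature in Wyman's work \cite{Wy} on integrals of eigenfunctions over curves.

We use the following standard facts \cite{Eb,HI,Es}. Each Busemann function $b(x)=\lim_{T\to\infty}(d(x,\gamma_v(-T))-T)$ is $C^2$, with $|\nabla b|=1$ and $\nabla^2b=U(\nabla b)$. Its level sets are the horospheres. Along a geodesic,
\begin{equation}\label{riccati}
U'+U^2+R_{\gamma'}=0.
\end{equation}
In the horizontal--vertical splitting of $T_vSX$, the unstable space is $E^u(v)=\{(z,U(v)z):z\perp v\}$. The stable space is the graph of $-U(-v)$. In the Sasaki metric, the Jacobian of $dg^t$ on $E^u(v)$ equals
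\[
\exp\Big(\int_0^t\tr U(g^sv)\,ds\Big)\,\frac{\det(I+U(g^tv)^2)^{1/2}}{\det(I+U(v)^2)^{1/2}} .
\]
The \emph{geometric potential} $\varphi^u(v)$ is minus the logarithmic derivative of this Jacobian at $t=0$. By \eqref{riccati},
\begin{equation}\label{potential}
\varphi^u=-\tr\big(U(I-R_v)(I+U^2)^{-1}\big).
\end{equation}
Hence the two distributions and $\varphi^u$ are at least as regular as $U$.

\begin{theorem}\label{horospheres}
Assume (H1). Every Busemann function $b$ satisfies
\[
\|\nabla^2b(x)-\nabla^2b(y)\|\le C\eps\sqrt{\log(1/\eps)}\qquad\text{if }\eps=d(x,y)\le1/2 .
\]
In particular, horospheres are uniformly $C^{2+\alpha}$ for every $\alpha<1$. Under (H2) the estimate holds with right side $C\eps^{1/2}$.
\end{theorem}

\begin{theorem}\label{surfaces}
Let $n=2$ and assume (H1). Then
\[
|\bfk(v)-\bfk(w)|\le C\rho(v,w)^{1/2}\qquad\text{for all }v,w\in SX .
\]
Under (H2) the estimate holds with exponent $1/3$. Consequently the stable and unstable distributions and the geometric potential are H\"older continuous on every closed surface without focal points.
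\end{theorem}

On surfaces, then, every result about H\"older potentials applies to the multiples of $\varphi^u$. In higher dimensions, the separate treatment of $\varphi^u$ in \cite{BCFT} is needed.

\begin{theorem}\label{higher}
Under (H2), we have $\|U(v)-U(w)\|\le C/\log(1/\rho(v,w))$ whenever $0<\rho(v,w)\le1/2$. For every $n\ge3$ this modulus is optimal. More precisely, there are a closed smooth rank one $n$-manifold of nonpositive curvature, a constant $c>0$, and vectors $v_j,w_j$ with $0<\rho_j=\rho(v_j,w_j)\to0$, such that
\[
|\tr U(v_j)-\tr U(w_j)|\ge\frac c{\log(1/\rho_j)},\qquad
|\varphi^u(v_j)-\varphi^u(w_j)|\ge\frac c{\log(1/\rho_j)} .
\]
\end{theorem}

The failure of Lipschitz regularity found in \cite{GN} turns out to be general.

\begin{theorem}\label{lipschitz}
Let $M$ be a closed rank one manifold of nonpositive curvature, of any dimension. If $U$ is Lipschitz on $SM$, then $M$ has no singular vectors. Equivalently \cite{Eb}, its geodesic flow is Anosov.
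\end{theorem}

Two special surfaces show that the estimates under (H1) are sharp. The first example is of the kind studied in \cite{GN}, and we verify it for completeness.

\begin{proposition}\label{sharp}
\textup{(a)} There is a closed smooth surface of nonpositive curvature on which $\bfk$ is not H\"older with any exponent greater than $1/2$.

\textup{(b)} There is a surface satisfying (H1) with a Busemann function $b$ and pairs of points $x_N,y_N$, at distances $\eps_N\to0$, such that
\[
|\Delta b(x_N)-\Delta b(y_N)|\ge c\,\eps_N\sqrt{\log(1/\eps_N)} .
\]
\end{proposition}

The surface in (b) is not constructed as the cover of a closed surface. We do not know whether the logarithm in Theorem \ref{horospheres} is needed on closed manifolds, although $C^3$ regularity fails there by \cite{BBB}. We do not claim that the exponents under (H2) are sharp.

The proofs rest on the idea of \cite{Wy} that horocycles can be exchanged for circles of a large finite radius $T$. The resulting error in curvature is at most $1/T$, however degenerate the geodesic is. Wyman used this to control the Hessian of a phase function. We use it to approximate $U$ by smooth functions. Although $dg^T$ may grow exponentially, we show that the derivatives of these approximations are $O(\sqrt{\log T})$ along horospheres, and $O(T)$ in all directions on a surface. The lower bounds come from the complementary fact that the curvature of an expanding horosphere cannot decay faster than $1/t$.

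\section{Reduction to spheres of finite radius}\label{reduction}

We assume (H2) and reduce the upper bounds to Lemma \ref{large radius} and Propositions \ref{leaf bound} and \ref{surface bound} below.

Fix $v\in SX$ and put $\sigma(t)=\gamma_v(-t)$. For a vector field $W$ along $\sigma$ we write
\[
q(W)=-\langle R(W,\sigma')\sigma',W\rangle ,
\]
which is nonnegative under (H1). Given $T>0$ and $z\in T_{\pi v}X$, let $Z$ be the Jacobi field along $\sigma$ with $Z(0)=z$ and $Z(T)=0$. Define
\[
A_T(v)z=-Z'(0).
\]
On $v^\perp$ this is the second fundamental form of the sphere of radius $T$ about $\sigma(T)$, while $A_T(v)v=v/T$. There are no conjugate points, so $A_T(v)$ is a symmetric operator depending smoothly on $v$. The index lemma gives
\begin{equation}\label{index}
\langle A_T(v)z,z\rangle=\min\Big\{\int_0^T\big(|W'|^2+q(W)\big)\,dt:\ W(0)=z,\ W(T)=0\Big\},
\end{equation}
with the minimum attained at $Z$. Since there are no focal points,
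\begin{equation}\label{monotone}
|Z|\text{ is nonincreasing on }[0,T].
\end{equation}
In particular $A_T\ge0$. Testing \eqref{index} with $\max(1-t,0)$ times a parallel field, we get
\begin{equation}\label{bounded}
0\le A_T(v)\le CI\qquad\text{for }T\ge1 .
\end{equation}

\begin{lemma}\label{large radius}
For all $v\in SX$ and $T>0$, we have $0\le A_T(v)-U(v)\le T^{-1}I$.
\end{lemma}

For surfaces of nonpositive curvature this is the comparison of circles with horocycles in \cite[\S4]{Wy}. We prove the general case in Section \ref{spheres}.

Let $\xi\in T_vSX$ be the velocity at $s=0$ of a curve $v(s)$. We write $\nabla_\xi A_T$ for the covariant derivative of $A_T(v(s))$ along $\pi v(s)$ at $s=0$. We associate to $\xi$ the Jacobi field
\[
Y(t)=\partial_s|_{s=0}\,\gamma_{v(s)}(-t)
\]
along $\sigma$. It satisfies $|Y(0)|^2+|Y'(0)|^2=|\xi|^2$ and $Y'\perp\sigma'$.

\begin{proposition}\label{leaf bound}
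Let $T\ge2$. For every $\xi$ we have $\|\nabla_\xi A_T\|\le Ce^{CT}|\xi|$. If $Y'(0)=-U(v)Y(0)$, then
\[
\|\nabla_\xi A_T\|\le
\begin{cases}
C\sqrt{\log T}\,|Y(0)|&\text{under (H1)},\\
CT\,|Y(0)|&\text{under (H2)}.
\end{cases}
\]
\end{proposition}

\begin{proposition}\label{surface bound}
Let $n=2$ and $T\ge2$. Let $\kappa_T(v)=\tr A_T(v)-1/T$ be the curvature at $\pi v$ of the circle of radius $T$ about $\gamma_v(-T)$. For every $\xi\in T_vSX$,
\[
|d\kappa_T(\xi)|\le
\begin{cases}
CT\,|\xi|&\text{under (H1)},\\
CT^2|\xi|&\text{under (H2)}.
\end{cases}
\]
\end{proposition}

We now deduce the upper bounds. Suppose $v(s)$ is a piecewise $C^1$ path from $v$ to $w$ lying over the geodesic from $\pi v$ to $\pi w$. Lemma \ref{large radius} gives
\begin{equation}\label{approx}
\|U(v)-U(w)\|\le\frac2T+\int\|\nabla_{\dot v(s)}A_T\|\,ds .
\end{equation}

For Theorem \ref{horospheres}, let $x(s)$ be the unit speed geodesic from $x$ to $y$ and take $v(s)=\nabla b(x(s))$. Its velocity has $Y(0)=\dot x(s)$ and
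\[
Y'(0)=-\nabla_{\dot x(s)}\nabla b=-U(v(s))Y(0).
\]
Under (H1), the right side of \eqref{approx} is therefore at most $2/T+C\eps\sqrt{\log T}$, and we choose $T=1/\eps$. Under (H2) it is at most $2/T+C\eps T$, and we choose $T=2\eps^{-1/2}$.

Any two vectors $v,w$ are joined by such a path of length $\rho=\rho(v,w)$: first translate $v$ in parallel, then rotate it. Since $U$ is bounded, we may assume that $\rho$ is small. For $n=2$, Lemma \ref{large radius} and Proposition \ref{surface bound} give
\[
|\bfk(v)-\bfk(w)|\le 2/T+CT\rho
\]
under (H1), and the same bound with $CT^2\rho$ under (H2). The choices $T=\rho^{-1/2}$ and $T=\rho^{-1/3}$ prove Theorem \ref{surfaces}. In any dimension, \eqref{approx} is at most $2/T+Ce^{CT}\rho$. The choice $T=\log(1/\rho)/2C$ proves the first assertion of Theorem \ref{higher}.

\section{Jacobi field bounds}

We first compute the derivative of $A_T$. The fields $Y$ and $Z$ are those of Section \ref{reduction}.

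\begin{lemma}\label{variation}
We have
\begin{align*}
\langle(\nabla_\xi A_T)z,z\rangle=\int_0^T\Big(&2\langle R(Y,\sigma')Z,Z'\rangle-2\langle R(Z,Y')\sigma',Z\rangle\\
&-\langle(\nabla_YR)(Z,\sigma')\sigma',Z\rangle\Big)\,dt .
\end{align*}
\end{lemma}

\begin{proof}
Put $\sigma_s(t)=\gamma_{v(s)}(-t)$. Extend $Z(t)$ to a field $W(s,t)$ by parallel transport along each curve $s\mapsto\sigma_s(t)$. Then $z(s)=W(s,0)$ is parallel and $W(s,T)=0$. By \eqref{index},
\[
\langle A_T(v(s))z(s),z(s)\rangle\le\int_0^T\big(|D_tW|^2-\langle R(W,\sigma_s')\sigma_s',W\rangle\big)\,dt ,
\]
with equality at $s=0$. Both sides are smooth in $s$, so they have the same derivative at $s=0$. At $s=0$ we have
\[
D_sW=0,\qquad D_sD_tW=R(Y,\sigma')Z,\qquad D_s\sigma_s'=Y'.
\]
Differentiating the right side, and using the symmetry of $\langle R(Z,a)a',Z\rangle$ in $a$ and $a'$, gives the formula.
\end{proof}

The first two terms in Lemma \ref{variation} contain a derivative of a Jacobi field. The sign of the curvature gives a comparable gain in the third. This is an instance of Glaeser's inequality \cite{Gl}; bounds of this type for the Gaussian curvature also appear in \cite{GW}.

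\begin{lemma}\label{glaeser}
Under (H1), any vectors $y,z$ at a point of $\sigma$ satisfy
\[
|\langle(\nabla_yR)(z,\sigma')\sigma',z\rangle|\le C\,|y|\,|z|\,q(z)^{1/2}.
\]
\end{lemma}

\begin{proof}
Translate $z$ and $\sigma'$ in parallel along $s\mapsto\exp(sy)$, and let $\phi(s)$ be the resulting value of $-\langle R(z,\sigma')\sigma',z\rangle$. Then $\phi\ge0$ and $|\phi''|\le C|y|^2|z|^2$ on $\R$. Hence
\[
0\le\phi(0)+s\phi'(0)+\tfrac12C|y|^2|z|^2s^2\qquad\text{for all }s\in\R .
\]
It follows that $\phi'(0)^2\le2C|y|^2|z|^2\phi(0)$.
\end{proof}

The quantities gained in this way are square integrable against the weight $1+t$.

\begin{lemma}\label{energy}
Let $T\ge1$, and let $W$ be a Jacobi field along $\sigma$ whose length is nonincreasing on $[0,T]$. Then $|W'|\le C|W(0)|$ on $[0,T]$, and
\[
\int_0^T(1+t)\big(|W'|^2+q(W)\big)\,dt\le C|W(0)|^2 .
\]
\end{lemma}

\begin{proof}
On $[0,T]$ we have $|W|\le|W(0)|$, and $|W''|\le C|W(0)|$ by the Jacobi equation. Taylor's formula in a parallel frame, on subintervals of length one, gives the bound on $W'$.

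Let $F=|W|^2/2$. Then $F''=|W'|^2+q(W)$ and $F'(T)\le0$. Therefore
\[
\int_0^T(1+t)F''\,dt=(1+T)F'(T)-F'(0)-F(T)+F(0)\le F(0)-F'(0).
\]
The right side is at most $C|W(0)|^2$.
\end{proof}

\section{Curvature of spheres}\label{spheres}

In \cite{Wy} the two-dimensional case of Lemma \ref{large radius} is obtained by subtracting two solutions of the Riccati equation. We use the integrated form of that computation, which is classical \cite{Gre,Eb,Es}.

\begin{proof}[Proof of Lemma \ref{large radius}]
Work in a parallel orthonormal frame along $\sigma$. Let $\mathcal Z_T$ be the matrix solution of the Jacobi equation with $\mathcal Z_T(0)=I$ and $\mathcal Z_T(T)=0$, so that $A_T=-\mathcal Z_T'(0)$.

Fix $S>T$. On $[0,T]$ the matrix $\mathcal Z_S$ is invertible, and $\mathcal Z_S^*\mathcal Z_S\le I$ by \eqref{monotone}. Hence
\[
B(t)=\int_0^t\big(\mathcal Z_S^*\mathcal Z_S\big)^{-1}\,d\tau\ \ge\ tI .
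\]
The Wronskian $\mathcal Z_S^*\mathcal Z_S'-\mathcal Z_S'^*\mathcal Z_S$ is constant and vanishes at $S$. Differentiating twice then shows that $\mathcal Z_SB$ solves the Jacobi equation. It has value $0$ and derivative $I$ at $t=0$. By uniqueness,
\[
\mathcal Z_T(t)=\mathcal Z_S(t)\big(I-B(t)B(T)^{-1}\big).
\]
Thus $A_T-A_S=B(T)^{-1}$, which lies between $0$ and $T^{-1}I$. Letting $S\to\infty$ proves the lemma.
\end{proof}

Since $A_S\to U$, the Jacobi field along $\sigma$ with data $(z,-U(v)z)$ is the locally uniform limit of the fields $\mathcal Z_Sz$. By \eqref{monotone},
\begin{equation}\label{limit field}
Y'(0)=-U(v)Y(0)\quad\Longrightarrow\quad|Y|\text{ is nonincreasing on }[0,\infty).
\end{equation}

The next lemma is the source of our lower bounds. Let $\lambda(v)\ge0$ be the least eigenvalue of $U(v)$ on $v^\perp$.

\begin{lemma}\label{slow decay}
Suppose the curvature is nonpositive. Then
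\begin{equation}\label{lower}
\lambda(g^tv)\ge\frac{\lambda(v)}{1+t\lambda(v)}\qquad\text{for }t\ge0 .
\end{equation}
Moreover, $v$ is singular if and only if $\lambda(g^tv)=0$ for all $t\in\R$.
\end{lemma}

\begin{proof}
The function $t\mapsto\lambda(g^tv)$ is locally Lipschitz. At a point of differentiability, let $z\perp\gamma_v'$ be a unit eigenvector for $\lambda$. Then \eqref{riccati} gives $\lambda'=\langle U'z,z\rangle\ge-\lambda^2$. This implies \eqref{lower}.

If $E$ is a parallel Jacobi field along $\gamma_v$, then $A_TE=E/T$ at each point, and so $UE=0$. Hence $\lambda$ vanishes along the orbit of a singular vector.

Conversely, suppose $\lambda(g^tv)=0$, and take $z\ne0$ orthogonal to $g^tv$ in the kernel of $U(g^tv)$. Follow the geodesic backward from time $t$, and let $Y$ be the Jacobi field with data $(z,0)$. The function $|Y|^2$ is convex, is nonincreasing by \eqref{limit field}, and has initial derivative zero. So it is constant, and $(|Y|^2)''\ge2|Y'|^2$ shows that $Y$ is parallel. Thus the space of orthogonal Jacobi fields along $\gamma_v$ that are parallel on $(-\infty,t]$ is nonzero. These finite-dimensional spaces decrease with $t$. If all of them are nonzero, so is their intersection.
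\end{proof}

\section{Conclusion of the proofs of Theorems \ref{horospheres} and \ref{surfaces}}

It remains to prove the two propositions of Section \ref{reduction}.

\begin{proof}[Proof of Proposition \ref{leaf bound}]
Since $\nabla_\xi A_T$ is symmetric, it suffices to bound the integral in Lemma \ref{variation} for $|z|=1$. By \eqref{monotone} and Lemma \ref{energy}, we have $|Z|\le1$ and $|Z'|\le C$. For general $\xi$, Gronwall's inequality gives $|Y|+|Y'|\le Ce^{Ct}|\xi|$. This proves the first assertion.

Now suppose $Y'(0)=-U(v)Y(0)$, and normalize $|Y(0)|=1$. By \eqref{limit field}, Lemma \ref{energy} applies to $Y$ as well as to $Z$. Under (H2) the integrand in Lemma \ref{variation} is therefore bounded, and the integral is at most $CT$.

Under (H1), Lemma \ref{glaeser} bounds the integrand by
\[
C\big(|Z'|+|Y'|+q(Z)^{1/2}\big).
\]
Since $q\ge0$, the Cauchy--Schwarz inequality bounds the integral by
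\[
C\Big(\int_0^T\frac{dt}{1+t}\Big)^{1/2}\Big(\int_0^T(1+t)\big(|Z'|^2+q(Z)+|Y'|^2+q(Y)\big)\,dt\Big)^{1/2}.
\]
By Lemma \ref{energy} this is at most $C\sqrt{\log T}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{surface bound}]
Let $K$ be the Gaussian curvature and $\nu$ a parallel unit normal along $\sigma$. Let $h$ and $j$ be the solutions of $u''+K(\sigma(t))u=0$ with
\[
h(0)=1,\quad h(T)=0,\qquad j(0)=0,\quad j'(0)=1 .
\]
We compute $\tr\nabla_\xi A_T$ from Lemma \ref{variation}. For $z=v$, both $Z$ and $Z'$ are multiples of $\sigma'$, and all three terms vanish. For $z=\nu(0)$ we have $Z=h\nu$. The fields $Z$, $Z'$ and $Y'$ are then all multiples of $\nu$, so the first two terms vanish. We are left with
\begin{equation}\label{dkappa}
d\kappa_T(\xi)=-\int_0^TdK(Y)\,h^2\,dt .
\end{equation}

The field $Y$ may grow exponentially, but the decay of $h$ compensates for this. On $[0,T]$ we have $0\le h\le1$, $h'\le0$, $j\ge0$ and $j'\ge0$, because there are no focal points. The Wronskian identity $j'h-jh'=1$ gives $j'h\le1$. Hence
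\begin{equation}\label{jh}
j(t)h(t)=h(t)\int_0^tj'(\tau)\,d\tau\le\int_0^tj'(\tau)h(\tau)\,d\tau\le t .
\end{equation}
The tangential component of $Y$ is constant, since $Y'\perp\sigma'$. Its normal component is
\[
y=y(0)h+\big(y'(0)-y(0)h'(0)\big)j ,
\]
and $|h'(0)|\le C$ by \eqref{bounded}. So $|Y|\le C|\xi|(1+j)$, and \eqref{jh} yields $|Y|h\le C|\xi|(1+t)$. Inserting this into \eqref{dkappa}, we find
\[
|d\kappa_T(\xi)|\le C|\xi|\int_0^T(1+t)\,|\nabla K|\,h\,dt .
\]
Under (H2) the right side is at most $CT^2|\xi|$. Under (H1), Lemma \ref{glaeser} gives $|\nabla K|\,h\le Cq(h\nu)^{1/2}$. By the Cauchy--Schwarz inequality and Lemma \ref{energy}, the integral is at most
\[
C\Big(\int_0^T(1+t)\,dt\Big)^{1/2}\Big(\int_0^T(1+t)\,q(h\nu)\,dt\Big)^{1/2}\le CT .\qedhere
\]
\end{proof}

\section{Lower bounds and examples}

In this section constants may depend on the example.

\begin{proof}[End of the proof of Theorem \ref{higher}]
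We use a graph manifold of the type introduced by Gromov \cite{Gro}.

Let $\Sigma$ be a compact hyperbolic surface of genus one with two geodesic boundary circles $\partial_\pm\Sigma$, each of length $1$. Choose a simple closed geodesic $\beta$ in its interior, and a geodesic arc $\tau$ from $\partial_-\Sigma$ to $\partial_+\Sigma$ perpendicular to both. Choose also geodesic rays $\sigma_\pm$ that leave $\partial_\pm\Sigma$ perpendicularly and are asymptotic to $\beta$. These are obtained in the universal cover by dropping a perpendicular from an endpoint of a lift of $\beta$ to a lift of $\partial_\pm\Sigma$.

Take $\delta$ so small that the $\delta$-collars of the boundary circles are embedded and disjoint, miss $\beta$, and meet $\tau$ and $\sigma_\pm$ only in their end segments. On each collar the metric is $dy^2+\cosh^2y\,dx^2$. Replace $\cosh y$ by a smooth convex function equal to $1$ near $y=0$ and to $\cosh y$ near $y=\delta$. This is possible because $\cosh\delta-\delta\sinh\delta<1<\cosh\delta$. The new metric has curvature $K\le0$ and is a product near the boundary. The curves $\beta$, $\tau$, $\sigma_\pm$ remain geodesics.

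Let $m=n-1\ge2$. For $i=1,\dots,m$ let $P_i=\Sigma\times(\R/\Z)^{m-1}$, with the torus coordinates labelled $\theta_l$, $l\in\{1,\dots,m\}\setminus\{i\}$. In $P_i$, parametrize both circles $\partial_\pm\Sigma$ by an arclength coordinate $\theta_i\in\R/\Z$. Put its origin at the foot of $\sigma_\pm$ if $i=1$, and at the endpoints of $\tau$ if $i\ne1$. Each boundary component $\partial_\pm P_i$ is now identified with $(\R/\Z)^m$. Glue $\partial_+P_i$ to $\partial_-P_{i+1}$ by this identification, with indices taken modulo $m$. The result is a closed smooth $n$-manifold $M$ of nonpositive curvature.

Define a geodesic $\gamma$ lying in the sheets $\Sigma\times\{0\}$ as follows. It runs backward along $\sigma_+$ in $P_1$ and crosses $P_2,\dots,P_m$ along $\tau$. At time $0$ it returns to $P_1$, where it follows $\sigma_-$ forever.

The normal bundle of $\gamma$ has a parallel orthonormal frame $e_1,\dots,e_m$ with $e_l=\pm\partial_{\theta_l}$ at each crossing. In this frame $R_{\gamma'}$ is diagonal. While $\gamma$ is in $P_i$, the $i$th entry is $K$ and the other entries vanish. Every entry is negative at some negative time. So $\gamma$ is not singular, and $M$ has rank one.

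Each $A_T(\gamma'(t))$ is diagonal in this frame, and hence so is $U(\gamma'(t))$. Its entries $u_l(t)\ge0$ solve scalar Riccati equations. No $u_l$ can vanish identically on $(-\infty,0)$, and $u_l'\ge-u_l^2$. Therefore $u_l(0)>0$. For $t\ge0$ and $l\ge2$ we have $u_l'=-u_l^2$. For $t\ge\delta$ we have $u_1'=1-u_1^2$. Thus
\[
u_1(t)=1+O(e^{-2t}),\qquad u_l(t)=\frac1{t+1/u_l(0)}\quad(l\ge2).
\]
By \eqref{potential},
\[
\tr U(\gamma'(t))=1+\frac{n-2}t+O(t^{-2}),\qquad
\varphi^u(\gamma'(t))=-1-\frac{n-2}t+O(t^{-2}).
\]
Along the closed geodesic $\beta\times\{0\}\subset P_1$, the corresponding entries are $1,0,\dots,0$. There $\tr U=1$ and $\varphi^u=-1$.

The curvature of $\Sigma$ is $-1$ near $\beta$. So $\rho(\gamma'(t),\beta'(t))\le Ce^{-t}$ for suitable lifts and a suitable parametrization of $\beta$. Take $v_j=\gamma'(j)$ and $w_j=\beta'(j)$. For large $j$ these vectors are distinct, and $1/j\ge1/(2\log(1/\rho_j))$. The theorem follows.
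\end{proof}

\begin{proof}[Proof of Theorem \ref{lipschitz}]
The number $\lambda(v)$ is the second smallest eigenvalue of $U(v)$. So if $U$ is Lipschitz, there is $L>0$ with $|\lambda(v)-\lambda(w)|\le L\rho(v,w)$ on $SX$.

Suppose $v\in SX$ is singular. Let $x\in X$ satisfy $d(x,\pi v)\le r:=1/(2L)$, and let $w$ be the unit vector at $x$ that is forward asymptotic to $v$. We claim that $\lambda(w)=0$.

Let $w_T$ be the unit vector at $x$ pointing to $\gamma_v(T)$, and let $T'=d(x,\gamma_v(T))$. Then $w_T\to w$ and $|T'-T|\le r$. By comparison with a Euclidean triangle, the angle between $g^{T'}w_T$ and $g^Tv$ is at most $\arcsin(r/T)$ for $T>r$. Since $\lambda(g^Tv)=0$, inequality \eqref{lower} gives
\[
\frac{\lambda(w_T)}{1+T'\lambda(w_T)}\le\lambda(g^{T'}w_T)\le L\arcsin(r/T).
\]
If $\lambda(w)>0$, multiplying by $T$ and letting $T\to\infty$ gives $1\le Lr=1/2$. This contradiction proves the claim.

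The distance between $\gamma_v(t)$ and $\gamma_w(t)$ is nonincreasing. The claim therefore applies to $g^tv$ and $g^tw$, and gives $\lambda(g^tw)=0$ for all $t\ge0$. By \eqref{lower} the same holds for $t<0$. So $w$ is singular, by Lemma \ref{slow decay}.

Repeating this in steps of length $r$, we find that every vector asymptotic to $v$ is singular. In particular the singular set contains a leaf of the stable horospherical foliation. On a closed rank one manifold of nonpositive curvature every such leaf is dense in $SM$, by Ballmann \cite[Theorem 3.7]{Ba}. The singular set is closed, so it is all of $SM$. This contradicts the rank one hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}\textup{(a)}]
Take a closed hyperbolic surface and a collar $dy^2+\cosh^2y\,dx^2$ about a simple closed geodesic. As above, replace $\cosh y$ by a smooth even convex function $f$ that equals $1+y^4$ near $y=0$ and $\cosh y$ near the ends of the collar. Then $K=-f''/f\le0$. A unit vector $v_0$ tangent to $\{y=0\}$ has $\bfk(v_0)=0$.

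Let $v_\theta$ be obtained by rotating $v_0$ through a small angle $\theta>0$. Along its geodesic, Clairaut's relation gives $(y')^2=1-f^{-2}\cos^2\theta$. While $y$ is small, it follows that
\[
\sin^2\theta\le(y')^2\le\theta^2+2y^4 .
\]
Put $T=\theta^{-1/2}/2$. By continuity, these inequalities give $|t|\sin\theta\le|y(t)|\le\theta^{1/2}$ for $|t|\le T$. Since $K=-12y^2/f$ there,
\[
\int_{-T}^0|K|\,dt\ge c\,\theta^2T^3\ge c'\theta^{1/2}.
\]

Let $u(t)=\bfk(g^tv_\theta)$. If $u(0)\ge1/(2T)$, then $u(0)\ge\theta^{1/2}$. Otherwise \eqref{lower} gives $u\le2u(0)$ on $[-T,0]$. Integrating \eqref{riccati}, we obtain
\[
u(0)\ge\int_{-T}^0|K|\,dt-4Tu(0)^2\ge c'\theta^{1/2}-2u(0).
\]
In both cases $\bfk(v_\theta)-\bfk(v_0)\ge c''\theta^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}\textup{(b)}]
Fix a smooth $\psi:\R\to[0,1]$ supported in $[-2,2]$, with $\psi'\ge1/4$ on $[0,1]$. For $N\ge2$ let $\chi_N:\R\to[0,1]$ be smooth, supported in $[1,e^N+1]$ and equal to $1$ on $[2,e^N]$, with two derivatives bounded uniformly in $N$. Put $s_N=10N$ and
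\[
a(t,s)=\sum_{N\ge2}\frac{\chi_N(t)}{4Nt^2}\,\psi\big(\sqrt N\,t\,(s-s_N)\big).
\]
The $N$th term is supported in the strip $|s-s_N|\le2$, and these strips are disjoint. For each $s$ we have $\int_0^\infty t\,a\,dt\le1/2$.

Let $h(t,s)$ be the solution of $h_{tt}=ah$ with $h(0,s)=1$ and $h_t=0$ for large $t$. It is obtained by solving backward from a positive constant and normalizing. It is smooth and positive, and it is convex and nonincreasing in $t$. Moreover
\[
1-h(\infty,s)=\int_0^\infty t\,a\,h\,dt\le1/2 .
\]
So $h\ge1/2$ everywhere, and $h\le1$ for $t\ge0$. The metric $dt^2+h^2ds^2$ on $\R^2$ is therefore complete, with curvature $K=-a\le0$.

For $t\ge0$, the distance from $(t,s)$ to $(T,0)$ lies between $T-t$ and $((T-t)^2+s^2)^{1/2}$. For $t<0$, we first move along the line $s=\text{const}$ to $t=0$. It follows that $b=-t$ is a Busemann function, and $\Delta b=-h_t/h$.

Differentiating $h_{tt}=ah$ in $s$ gives $\big(h^2(h_s/h)_t\big)_t=a_sh^2$. Hence
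\begin{equation}\label{hs}
\partial_s\Delta b=-(h_s/h)_t=h^{-2}\int_t^\infty a_sh^2\,d\tau .
\end{equation}

We check (H1). The curvature is supported in $t\ge1$, where $1/2\le h\le1$ and $h_t$ is bounded. The partial derivatives of $a$ of order at most two are bounded. The only other term in $\nabla^2K$ that needs an estimate is $a_sh_s/h$, which comes from the Christoffel symbol $h_s/h$. In the $N$th strip,
\[
|a_s|\le CN^{-1/2}t^{-1}\chi_N(t),\qquad\text{so}\qquad\int_0^\infty|a_s|\,dt\le C\sqrt N .
\]
By \eqref{hs} and $h_s(0,s)=0$, we get $|h_s/h|\le C\sqrt N\,t$ for $t\ge0$. Thus $a_sh_s/h$ is bounded, and (H1) holds.

Finally let $\delta_N=N^{-1/2}(e^N+1)^{-1}$. If $0\le s-s_N\le\delta_N$, the argument of $\psi$ lies in $[0,1]$ on the support of $\chi_N$. Then \eqref{hs} gives
\[
\partial_s\Delta b(0,s)\ge\frac1{64\sqrt N}\int_2^{e^N}\frac{dt}t\ge c\sqrt N .
\]
The points $x_N=(0,s_N)$ and $y_N=(0,s_N+\delta_N)$ are at distance $\eps_N\in[\delta_N/2,\delta_N]$, and $\log(1/\eps_N)\le CN$. Therefore
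\[
\Delta b(y_N)-\Delta b(x_N)\ge c\,\delta_N\sqrt N\ge c'\eps_N\sqrt{\log(1/\eps_N)} .\qedhere
\]
\end{proof}

\end{document}
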